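# The Castelnuovo–de Franchis inequality in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A minimal surface of general type with irregularity $q$ and no pencil of genus greater than $q/2$ is shown to satisfy $K^2\ge 3\sqrt2\,q^{3/2}-O(q)$, in any characteristic. The exponent $3/2$ is optimal in every positive characteristic.

## §1 Introduction

Let $X$ be a smooth projective variety over an algebraically closed field $k$, and let $q=q(X)$ be the dimension of its Albanese variety. A *pencil of genus $g$* on $X$ is a morphism $f$ onto a smooth curve $B$ of genus $g$ with $f_*\mathcal O_X=\mathcal O_B$. Write $b=b(X)$ for the largest genus of a pencil on $X$, and put $b=0$ if there is none. Then $b\le q$.

Over $\mathbb C$, a surface whose irregularity is large compared with its other invariants must carry a pencil. The inequality of Castelnuovo and de Franchis says that a surface of general type with $b\le1$ satisfies
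$$\chi(\mathcal O_X)\ge q-2 .$$
See [MP] for a survey and [PP] for higher dimensions. The proof finds two independent 1-forms with zero wedge product and integrates them. This step is unavailable in characteristic $p$, where global 1-forms need not be closed and the Albanese map can be inseparable.

Several classical inequalities are in fact false in characteristic $p$ (see [Li]). Others survive. Yuan and Zhang [YZ] proved the Severi inequality $K_X^2\ge4\chi(\mathcal O_X)$ for minimal surfaces of general type and maximal Albanese dimension. Conti [C] refined it by a term linear in $q$ when $K_X^2<\frac92\chi(\mathcal O_X)$. Gu, Sun and Zhou [GSZ] proved $K_X^2\le32\chi(\mathcal O_X)$ for all minimal surfaces of general type. The published lower bounds in terms of $q$ that we know of are all linear. They leave the following problem open.

**Problem.** In characteristic $p$, how small can $K_X^2$ and $\chi(\mathcal O_X)$ be, in terms of $q$, for a minimal surface of general type without pencils of large genus?

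We show that the order of magnitude is exactly $q^{3/2}$.

**Theorem 1.** *Let $X$ be a minimal surface of general type with $q\ge2$. Then*
$$K_X^2\ \ge\ \tfrac32\,q\cdot\min\left\{\sqrt{8q-9}-7,\ \ 2(q-b)-5\right\}.$$
*If $b\le q/2$, then*
$$K_X^2\ge\tfrac32\,q\left(\sqrt{8q-9}-7\right),\qquad \chi(\mathcal O_X)\ge\tfrac18\,q\left(\sqrt{8q-9}-10\right).$$

**Theorem 2.** *Suppose $\operatorname{char}k=p>0$, and let $s\ge3$ be a power of $p$. There is a minimal surface $X$ of general type over $k$ with*
$$q=\tfrac12\,s(s-1)(s^2+1),\qquad b\le q/2,\qquad 4\chi(\mathcal O_X)\le K_X^2\le(4s+1)^2s^4 .$$
*In particular $K_X^2<46\,q^{3/2}$ for large $s$.*

Theorem 1 assumes nothing about the characteristic, the Albanese variety or the separability of the Albanese map. It gives the Castelnuovo–de Franchis inequality in every characteristic once $q\ge42$. We do not decide that inequality for smaller $q$, and we do not determine the best coefficient of $q^{3/2}$.

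The same argument bounds the irregularity of étale covers in any dimension.

**Theorem 3.** *Let $X$ be a smooth projective variety of dimension at least $2$. There is a constant $c$ such that every connected finite étale cover $X'\to X$, of degree $d$, satisfies*
$$q(X')\le c\,d^{2/3}\qquad\text{or}\qquad q(X')\bigl(q(X')-b(X')\bigr)\le c\,d .$$

The main tool is an upper bound for $q$ in terms of a Seshadri constant (Proposition 2.2). We obtain it by twisting a line bundle by a large multiple of the Poincaré class and counting sections that vanish to high order along a diagonal. This use of the Poincaré class comes from the work of Mumford [Mu] and Vojta [V] on Mordell's conjecture. The way we combine adjunction with the Hodge index theorem to bound a Seshadri constant from below is standard; see for instance [BS].

Cohomology is étale cohomology with coefficients in $\overline{\mathbb Q}_\ell$, where $\ell\ne\operatorname{char}k$, unless a sheaf is indicated.

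## §2 Proof of Theorem 1

The invariants in the theorem are unchanged when $k$ is enlarged, so we assume that $k$ is uncountable.

For a nef divisor $L$ and a point $x\in X$, the Seshadri constant is
$$\varepsilon(L;x)=\inf_{D\ni x}\frac{L\cdot D}{\operatorname{mult}_xD},$$
where $D$ runs over the irreducible curves through $x$. Equivalently, it is the largest $e$ for which $L-eE$ is nef on the blow-up of $x$, where $E$ is the exceptional divisor. If $L$ is ample and $0<e<\varepsilon(L;x)$, then $L-eE$ is ample.

We first construct the class by which we shall twist.

**Lemma 2.1.** *Let $C\subset X$ be a smooth curve obtained by taking successive smooth ample divisors, and let $x\in C$. Let $\Delta=\{(c,c)\}\subset C\times X$. There is $P\in\operatorname{Pic}(C\times X)\otimes\mathbb Q$ such that*

1. *$P$ is trivial on $\{x\}\times X$ and on $C\times\{x\}$;*
2. *$P^3=0$ in cohomology;*
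3. *$P\cdot\Delta=P^2\cdot(C\times C)=-2q$.*

*Proof.* Let $J=\operatorname{Pic}^0(C)$, with its principal polarization $\theta$. The restriction map
$$i:\operatorname{Pic}^0(X)_{\rm red}\to J$$
has finite kernel by the weak Lefschetz theorem. Hence $\hat i\theta i$ is a polarization, and we can define the $\mathbb Q$-homomorphism
$$\psi=(\hat i\theta i)^{-1}\hat i\theta:\ J\to\operatorname{Pic}^0(X)_{\rm red}.$$
Then $\varphi=i\psi$ is an idempotent of $\operatorname{End}(J)\otimes\mathbb Q$. It is fixed by the Rosati involution $\dagger$, and its trace on $H^1$ is $2q$.

Choose $\nu>0$ such that $\nu\psi$ is a homomorphism. The morphism $c\mapsto\nu\psi(\mathcal O_C(c-x))$ corresponds to a line bundle on $C\times X$ that is trivial on $C\times\{x\}$. Let $P$ be $1/\nu$ times its class. Then (1) holds. It follows that the cohomology class of $P$ lies in $H^1(C)\otimes H^1(X)$, which gives (2).

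The restriction $Z$ of $P$ to $C\times C$ has degree zero on both rulings and induces $\varphi$ on $J$. For such a correspondence, Weil's formulas [W] read
$$Z\cdot\Delta=-\operatorname{Tr}\varphi,\qquad Z^2=-\operatorname{Tr}(\varphi\varphi^\dagger).$$
Both numbers equal $-2q$. ∎

**Proposition 2.2.** *Let $X$ be a smooth projective variety of dimension $n$, let $L$ be a nef divisor, and let $0<e\le\varepsilon(L;x)$ for some $x\in X$. Then*
$$q\ \le\ \frac n{n+1}\cdot\frac{K_X\cdot L^{n-1}}{e^{n-1}}+n\,\frac{L^n}{e^n}.$$

*Proof.* Adding a small ample class to $L$ does not decrease $\varepsilon(L;x)$. By continuity and homogeneity we may therefore assume that $L$ is ample, that $e$ is rational and that $e<\varepsilon(L;x)$.

Cutting by general members of a high multiple of $L$ through $x$, we get a curve $C\ni x$ as in Lemma 2.1. Its class is $rL^{n-1}$ for some $r>0$. Let $\pi:C\times X\to C$ be the projection and let $I$ be the ideal sheaf of $\Delta$. For $t\in\mathbb Q$ and large divisible $N$, put
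$$M=\operatorname{pr}_2^*L+tP,\qquad \mathcal F_N=\mathcal O(NM)\otimes I^{eN}.$$

*Step 1: $\chi(\mathcal F_N)\le h^0(X,NL)$.*

We have $I^j/I^{j+1}=\operatorname{Sym}^j(\Omega_X|_C)$, so $\mathcal O/I^{eN}$ is flat over $C$. Hence $\mathcal F_N$ is flat over $C$. Its restriction to the fibre over $c$ is
$$\mathcal O_X(NL)\otimes\alpha_c\otimes\mathfrak m_c^{eN},$$
where $\alpha_c\in\operatorname{Pic}^0(X)$ and $\alpha_x$ is trivial.

For large $N$, the higher cohomology of $\mathcal O_X(NL)\otimes\alpha$ vanishes for all $\alpha\in\operatorname{Pic}^0(X)$. Since $\mathcal O_X/\mathfrak m_c^{eN}$ has finite support, the restrictions of $\mathcal F_N$ to the fibres have no $H^i$ for $i\ge2$. Thus $R^i\pi_*\mathcal F_N=0$ for $i\ge2$.

On the fibre over $x$ the group $H^1$ vanishes too, by Serre vanishing for the ample class $L-eE$. So $R^1\pi_*\mathcal F_N$ has finite support. The Leray spectral sequence now gives $H^i(\mathcal F_N)=0$ for $i\ge2$, and therefore
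$$\chi(\mathcal F_N)\le h^0(\mathcal F_N)\le h^0(C\times X,NM).$$

The class $M$ has degree zero on every curve $C\times\{y\}$. A section of $NM$ that vanishes on $\{x\}\times X$ has a zero on each of these curves, so it vanishes identically. Hence $h^0(C\times X,NM)\le h^0(X,NL)$.

*Step 2: the leading term of $\chi(\mathcal F_N)$.*

We have
$$\chi(\mathcal F_N)=\chi(NM)-\sum_{0\le j<eN}\chi\bigl(C,\ \operatorname{Sym}^j(\Omega_X|_C)\otimes\mathcal O(NM)|_\Delta\bigr).$$
The bundle $\operatorname{Sym}^j(\Omega_X|_C)$ has rank $\binom{j+n-1}{n-1}$ and slope $\frac jnK_X\cdot C$. By Riemann–Roch,
$$\chi(\mathcal F_N)=\frac{N^{n+1}}{(n+1)!}\Bigl(M^{n+1}-(n+1)e^n\,M\cdot\Delta-e^{n+1}K_X\cdot C\Bigr)+O(N^n).$$
Since $h^0(X,NL)=O(N^n)$, Step 1 shows that the expression in parentheses is at most $0$.

Lemma 2.1 gives
$$M^{n+1}=\binom{n+1}2t^2\cdot\frac{-2q}r,\qquad M\cdot\Delta=rL^n-2qt.$$
Take $t=re^n/n$ and divide by $r$. We obtain
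$$\frac{n+1}n\,q\,e^{2n}-(n+1)e^nL^n-e^{n+1}K_X\cdot L^{n-1}\le0,$$
which is the assertion. ∎

*Remark.* With $e=\varepsilon(L;x)$ and $L$ ample, equality holds for every curve and for $\mathbb P^n$.

To use the proposition we need a lower bound for the Seshadri constant. It comes from the genus of the curves through a very general point.

**Lemma 2.3.** *Let $X$ be a smooth projective surface and let $x\in X$ be very general. Let $D$ be an irreducible curve through $x$, of geometric genus $g$. Then one of the following holds:*

(a) *$g\ge q$;*

(b) *$D$ is smooth at $x$, $D^2\le0$, and $g\ge q-b$.*

*Proof.* The Albanese variety $A$ has countably many abelian subvarieties $A'\ne A$. For each of them the map $X\to A/A'$ is nonconstant. If it is generically finite, we choose $x$ outside the finitely many curves that it contracts.

Otherwise its Stein factorization is a pencil $f:X\to B$. The image of $B$ generates $A/A'$, so
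$$q-\dim A'\le g(B)\le b.$$
The map $f$ is smooth on a dense open set. Indeed, $k(B)$ is algebraically closed in $k(X)$, so in characteristic $p$ a separating variable of $k(B)$ is not a $p$-th power in $k(X)$. We choose $x$ in this open set.

Now let $A'$ be the image in $A$ of the Jacobian of the normalization of $D$. Then $g\ge\dim A'$. If $A'=A$, we get (a). If not, $X\to A/A'$ contracts $D$. By the choice of $x$, the curve $D$ then lies in a fibre of the corresponding pencil, and this fibre is smooth at $x$. This gives (b). ∎

**Proposition 2.4.** *Let $X$ be a smooth projective surface with $q\ge2$. Let $L$ be a nef and big divisor such that $L-K_X$ is nef. Then*
$$L^2\ge\tfrac32\,q\cdot\min\left\{\sqrt{8q-9}-7,\ \ 2(q-b)-5\right\}.$$

*Proof.* Put $V=L^2$ and $\varepsilon=\varepsilon(L;x)$, where $x$ is very general. Since $L$ is big, $\varepsilon>0$. Since $K_X\cdot L\le V$, Proposition 2.2 gives
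$$q\,\frac{\varepsilon^2}V\le\frac23\,\varepsilon+2. \tag{1}$$
Consequently
$$V\ge\frac{3q\varepsilon^2}{2(\varepsilon+3)}\ge\frac32\,q(\varepsilon-3). \tag{2}$$
It remains to prove that $\varepsilon\ge2(q-b)-2$ or $\varepsilon\ge\sqrt{8q-9}-4$.

Let $D$ be an irreducible curve of geometric genus $g$ and multiplicity $m\ge1$ at $x$. Put $e=L\cdot D/m$. In case (b) of Lemma 2.3, adjunction gives
$$e\ge K_X\cdot D\ge2(q-b)-2. \tag{3}$$
In case (a), adjunction and the Hodge index theorem give
$$2q-2\le K_X\cdot D+D^2-m(m-1)\le(e+1)m-\Bigl(1-\frac{e^2}V\Bigr)m^2 .$$
If $e^2<V$, maximizing the right-hand side over $m$ yields
$$(q-1)\Bigl(1-\frac{e^2}V\Bigr)\le\frac{(e+1)^2}8. \tag{4}$$
If $e^2\ge V$, then (4) is trivial.

Both $e\ge2(q-b)-2$ and (4) are closed conditions on $e$, so one of them holds for the infimum $\varepsilon$. In the first case we are done. In the second, we add (4) to (1) and get
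$$8(q-1)\le(\varepsilon+1)^2+\frac{16}3\,\varepsilon+16\le(\varepsilon+4)^2+1 .$$
Thus $\varepsilon\ge\sqrt{8q-9}-4$. ∎

**Theorem 2.5 = Theorem 1.** *A minimal surface of general type with $q\ge2$ satisfies*
$$K_X^2\ge\tfrac32\,q\cdot\min\left\{\sqrt{8q-9}-7,\ \ 2(q-b)-5\right\}.$$
*If $b\le q/2$, the minimum is the first term, and $\chi(\mathcal O_X)\ge\frac18q\left(\sqrt{8q-9}-10\right)$.*

*Proof.* Apply Proposition 2.4 with $L=K_X$. If $b\le q/2$, then
$$2(q-b)-5\ge q-5\ge\sqrt{8q-9}-7,$$
because $(q+2)^2\ge8q-9$.

The Betti numbers of $X$ satisfy $b_1=b_3=2q$, so $c_2(X)=2-4q+b_2\ge-4q$. Noether's formula gives
$$\chi(\mathcal O_X)\ge\frac{K_X^2-4q}{12}\ge\frac q8\Bigl(\sqrt{8q-9}-\frac{29}3\Bigr).\qquad∎$$

*Remark.* In characteristic $0$, a curve through a very general point satisfies $D^2\ge m(m-1)$ by [EL]. Then either $e^2\ge V/2$, or $m=1$ and $D^2\le0$, in which case (3) holds. For $b\le q/2$, inequalities (1) and (2) then give a lower bound for $V$ that is quadratic in $q$. So the growth exhibited in the next section occurs only in positive characteristic.

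## §3 Proof of Theorem 2

Let $s\ge3$ be a power of $p=\operatorname{char}k$. Consider the Hermitian forms
$$f=\sum_{i,j=1}^2a_{ij}\,u_iu_j^s,\qquad a_{ij}\in\mathbb F_{s^2},\quad a_{ji}=a_{ij}^s .$$
They form a 4-dimensional $\mathbb F_s$-vector space $U$ of homogeneous polynomials of degree $s+1$ in $k[u_1,u_2]$.

If the matrix $(a_{ij})$ has rank $2$, the partial derivatives $\sum_ja_{ij}u_j^s$ of $f$ have no common zero on $\mathbb P^1$. The forms of rank $1$ are the nonzero elements of the lines $\mathbb F_s\lambda^{s+1}$, where $\lambda$ is a linear form over $\mathbb F_{s^2}$, taken up to a scalar. There are $s^2+1$ such lines.

Choose a basis $f_1,\dots,f_4$ of $U$ and define
$$X^\circ=\{\,z_i^s-z_i=f_i(u_1,u_2),\quad i=1,\dots,4\,\}\subset\mathbb A^6 .$$
This is a finite étale Galois cover of $\mathbb A^2$ with group $G=\mathbb F_s^4$.

For $f=\sum c_if_i\in U$, the function $z_f=\sum c_iz_i$ satisfies $z_f^s-z_f=f$. In particular, for each $\lambda$ the pair $(\lambda,z_{\lambda^{s+1}})$ maps $X^\circ$ dominantly to the Hermitian curve
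$$B_\lambda:\quad z^s-z=\lambda^{s+1}.$$
We use the same name for its projective closure, a smooth plane curve of genus $s(s-1)/2\ge3$.

For a polynomial $f$, let $\mathcal L_f$ be the rank one sheaf attached to the cover $y^p-y=f$ and a fixed nontrivial character of $\mathbb F_p$. We use the following result of Deligne, in the form obtained from his statement by Poincaré duality.

**Proposition 3.1 (Lemme 8.5 in [D]).** *Let $f$ be a polynomial in $n$ variables over a finite field of characteristic $p$. Suppose that its degree $\delta$ is prime to $p$ and that its leading form defines a smooth hypersurface in $\mathbb P^{n-1}$. Then $H^i(\mathbb A^n_k,\mathcal L_f)$ vanishes for $i\ne n$ and has dimension $(\delta-1)^n$ for $i=n$.*

**Lemma 3.2.** *The surface $X^\circ$ is connected. It is birational to a minimal surface $X$ of general type and of maximal Albanese dimension, and*
$$H^1(X)=\bigoplus_\lambda H^1(B_\lambda).$$
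*Different summands have no character of $G$ in common.*

*Proof.* The function $y=z_f+z_f^p+\dots+z_f^{s/p}$ satisfies $y^p-y=f$. In this way the elements of $U$ correspond bijectively to the characters of $G$, and
$$H^i(X^\circ)=\bigoplus_{f\in U}H^i(\mathbb A^2,\mathcal L_f).$$
We compute $H^0$ and $H^1$ with Proposition 3.1.

- A form of rank $2$ contributes to neither group.
- For a form of rank $1$, the sheaf $\mathcal L_f$ is pulled back from $\mathbb A^1$. It has $H^0=0$ and $\dim H^1=s$.
- The form $f=0$ contributes one dimension to $H^0$ and nothing to $H^1$.

So $X^\circ$ is connected, and $H^1(X^\circ)$ is the sum of $s^2+1$ pieces of dimension $s(s-1)$, one for each line $\mathbb F_s\lambda^{s+1}$.

The map $X^\circ\to B_{u_1}\times B_{u_2}$ is dominant and separable. Hence a smooth projective model of $X^\circ$ is of general type and of maximal Albanese dimension. Let $X$ be its minimal model. The group $G$ acts on $X$, and the rational maps $X\to B_\lambda$ are morphisms because $B_\lambda$ has positive genus.

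We have injections $H^1(B_\lambda)\subset H^1(X)\subset H^1(X^\circ)$. By equivariance, $H^1(B_\lambda)$ lies in the piece belonging to $\lambda$. It has dimension $s(s-1)$, so it equals that piece. ∎

**Lemma 3.3.** *The surface $X$ has no pencil of genus greater than $q/2$.*

*Proof.* We start with a general observation. Let $h$ be a pencil and let $h'$ be a nonconstant map to a smooth curve. If $h^*H^1\cap h'^*H^1\ne0$, then $h'$ contracts every fibre of $h$, and so factors through $h$. Indeed, suppose a component of a fibre of $h$ is not contracted. Restriction to its normalization is then injective on $h'^*H^1$ and zero on $h^*H^1$.

Suppose $h$ has genus greater than $q/2$, and put $W=h^*H^1$. Then $\dim W>\frac12\dim H^1(X)$, so $W\cap\gamma^*W\ne0$ for every $\gamma\in G$. By the observation, $h\circ\gamma$ factors through $h$. Thus $W$ is stable under $G$, and Lemma 3.2 gives
$$W=\bigoplus_\lambda\bigl(W\cap H^1(B_\lambda)\bigr).$$

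Since $\dim W>q>s(s-1)$, at least two summands are nonzero. By the observation again, two independent linear forms in $u_1,u_2$ are constant on the fibres of $h$. This contradicts the finiteness of $X^\circ\to\mathbb A^2$. ∎

**Lemma 3.4.** *We have $K_X^2\le(4s+1)^2s^4$.*

*Proof.* Let $\rho:\bar X\to\mathbb P^2$ be the normalization of $\mathbb P^2$ in $k(X)$. It is separable of degree $s^4$, and étale outside the line at infinity $H$. We have
$$K_{\bar X}\sim-3\rho^*H+R,$$
where $R$ is the divisor of the different.

Let $\mathcal O$ be the local ring of the generic point of $H$, with uniformizer $t$. Write $f_i=\beta_it^{-s-1}$, where $\beta_i$ is a unit. The element $w_i=1/(tz_i)$ is a root of
$$F_i(w)=\beta_iw^s+t^sw^{s-1}-t,$$
so it is integral over $\mathcal O$. The equation shows that $w_i^{s-1}$ divides $t$. Hence $F_i'(w_i)=-t^sw_i^{s-2}$ divides $t^{s+1}$.

Since $k(X)$ has degree $s^4$ over $k(u_1,u_2)$, the ring
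$$T=\bigotimes_{i=1}^4\mathcal O[w]/(F_i)$$
is an $\mathcal O$-order in $k(X)$. By Euler's formula, its dual for the trace form is $\bigl(\prod_iF_i'(w_i)\bigr)^{-1}T$. The integral closure of $\mathcal O$ contains $T$, so its dual is contained in the dual of $T$. The different therefore divides $\prod_iF_i'(w_i)$, which means
$$R\le4(s+1)\rho^*H .$$

A pluricanonical form on $X$ is regular on the smooth locus of $\bar X$. Consequently
$$h^0(X,NK_X)\le h^0\bigl(\bar X,\ N(4s+1)\rho^*H\bigr)$$
for all $N>0$. Comparing the coefficients of $N^2$ proves the lemma. ∎

**Theorem 3.5 = Theorem 2.** *The minimal surface $X$ of general type satisfies*
$$q=\tfrac12\,s(s-1)(s^2+1),\qquad b\le q/2,\qquad 4\chi(\mathcal O_X)\le K_X^2\le(4s+1)^2s^4 ,$$
*and $K_X^2<46\,q^{3/2}$ for large $s$.*

*Proof.* The inequality $4\chi(\mathcal O_X)\le K_X^2$ is the Severi inequality of [YZ]. It applies because $X$ has maximal Albanese dimension. The other displayed assertions are Lemmas 3.2, 3.3 and 3.4. Finally, $(4s+1)^2s^4/q^{3/2}$ tends to $32\sqrt2<46$. ∎

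## §4 Irregularity of étale covers

The irregularity of an étale cover of a fixed variety is at most linear in the degree, and linear growth occurs for covers pulled back from a curve.

Over $\mathbb C$, consider a tower of Galois covers converging to the universal cover. By the theorems of Lück [Lu] and Gromov [G], linear growth in such a tower forces the fundamental group to be commensurable with that of a curve. Other sequences of covers are studied in [DL]. Proposition 2.4 gives a power saving that holds for all covers and in all characteristics.

**Theorem 4.1 = Theorem 3.** *Let $X$ be a smooth projective variety of dimension at least $2$. There is a constant $c$ such that every connected finite étale cover $X'\to X$, of degree $d$, satisfies*
$$q(X')\le c\,d^{2/3}\qquad\text{or}\qquad q(X')\bigl(q(X')-b(X')\bigr)\le c\,d .$$

*Proof.* By taking successive smooth ample divisors, choose a surface $S$ and a curve $C$ with $C\subset S\subset X$. Choose an ample divisor $L$ on $S$ such that $L-K_S$ is nef.

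The preimages $C'\subset S'\subset X'$ are also cut out by successive smooth ample divisors. They are therefore connected. Put $q=q(X')$. By the weak Lefschetz theorem, $\operatorname{Alb}(S')\to\operatorname{Alb}(X')$ is an isogeny, and
$$q\le g(C')\le d\,g(C). \tag{5}$$

We claim that $b(S')\le b(X')$. Let $S'\to B$ be a pencil of positive genus. Using the isogeny, we get a morphism $a:X'\to\operatorname{Jac}(B)$ such that $a(S')$ is a curve generating $\operatorname{Jac}(B)$. Let $\Theta$ be the pullback under $a$ of a very ample class. Then $\Theta^2\cdot S'=0$.

If $a(X')$ had dimension at least $2$, the class $\Theta^2$ would be represented by a nonzero effective cycle. Such a cycle has positive intersection with $S'$, because $S'$ is an intersection of ample divisors. So $a(X')$ is a curve, and the Stein factorization of $a$ is a pencil of genus at least $g(B)$. This proves the claim.

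We may assume $q\ge2$. Since $S'\to S$ is étale, Proposition 2.4 applies to the pullback of $L$. It gives
$$d\,L^2\ge\tfrac32\,q\left(\sqrt{8q-9}-7\right)\qquad\text{or}\qquad d\,L^2\ge\tfrac32\,q\bigl(2(q-b(X'))-5\bigr).$$
The first inequality implies $q\le c\,d^{2/3}$. The second, together with (5), implies $q\,(q-b(X'))\le c\,d$. In both cases $c$ depends only on $L^2$ and $g(C)$. ∎

*Example.* Let $X=B\times F$ be a product of curves of genus at least $2$. Take $X'=B'\times F'$, where $B'\to B$ and $F'\to F$ are étale covers with $g(B')\ge g(F')$. Then $q(X')-b(X')=g(F')$, and $q(X')\,g(F')$ is comparable to $d$. So the order of magnitude in the second alternative cannot be improved. We do not know whether the exponent $2/3$ in the first alternative is attained in characteristic $p$.

## References

[BS] T. Bauer and T. Szemberg, *Seshadri constants on surfaces of general type*, Manuscripta Math. 126 (2008), 167–175.

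[C] F. C. G. Conti, *Surfaces close to the Severi lines in positive characteristic*, arXiv:2111.08622.

[D] P. Deligne, *La conjecture de Weil. I*, Publ. Math. IHÉS 43 (1974), 273–307.

[DL] L. F. Di Cerbo and L. Lombardi, *$L^2$-Betti numbers and convergence of normalized Hodge numbers via the weak generic Nakano vanishing theorem*, arXiv:1906.06279.

[EL] L. Ein and R. Lazarsfeld, *Seshadri constants on smooth surfaces*, Astérisque 218 (1993), 177–186.

[G] M. Gromov, *Sur le groupe fondamental d'une variété kählérienne*, C. R. Acad. Sci. Paris 308 (1989), 67–70.

[GSZ] Y. Gu, X. Sun and M. Zhou, *Slope inequalities and a Miyaoka–Yau type inequality*, J. Eur. Math. Soc. 25 (2023), 611–632.

[Li] C. Liedtke, *Algebraic surfaces in positive characteristic*, arXiv:0912.4291.

[Lu] W. Lück, *Approximating $L^2$-invariants by their finite-dimensional analogues*, Geom. Funct. Anal. 4 (1994), 455–481.

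[MP] M. Mendes Lopes and R. Pardini, *The geography of irregular surfaces*, in Current Developments in Algebraic Geometry, MSRI Publ. 59; arXiv:0909.5195.

[Mu] D. Mumford, *A remark on Mordell's conjecture*, Amer. J. Math. 87 (1965), 1007–1016.

[PP] G. Pareschi and M. Popa, *Strong generic vanishing and a higher-dimensional Castelnuovo–de Franchis inequality*, Duke Math. J. 150 (2009), 269–285.

[V] P. Vojta, *Siegel's theorem in the compact case*, Ann. of Math. 133 (1991), 509–548.

[W] A. Weil, *Variétés abéliennes et courbes algébriques*, Hermann, Paris, 1948.

[YZ] X. Yuan and T. Zhang, *Relative Noether inequality on fibered surfaces*, Adv. Math. 259 (2014), 89–115.
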